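\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[a4paper,textwidth=6.15in,textheight=9.05in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\rot}{\psi_{\rm rot}}
\newcommand{\dil}{\psi_{\rm dil}}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arsinh}{arsinh}
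\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks[1]
\title{Nondegeneracy of the Sadovskii vortex in the whole plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Sadovskii vortex patch is nondegenerate under perturbations with no symmetry, which may deform the two lobes independently and bend the interface between them. Every finite-energy solution of the linearized steady equation in the plane is a translation. If the travelling velocity may vary, rotation and dilation are the only further solutions. This holds for every Sadovskii profile, and the proof uses no computer. Del Pino, Musso and Wei had treated mirror-symmetric perturbations of the profiles in an explicit band, by interval arithmetic. Without mirror symmetry the linearized form has infinite Morse index. We take the pressure and the flow angle as coordinates, derive a monotonicity formula from the Makar-Limanov inequality, and combine it with an index count at the contact points.
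\end{abstract}
\maketitle

\section{Introduction}
The Sadovskii vortex is a travelling solution of the planar Euler equation made of two patches of vorticity $+1$ and $-1$ which share a boundary segment. Write $X=(x,y)$, $Y=(\xi,\eta)$, and let
\[
 G(X,Y)=\frac1{4\pi}\log\frac{(x-\xi)^2+(y+\eta)^2}{(x-\xi)^2+(y-\eta)^2}.
\]
Let $f\in C([-1,1])$ be even, positive on $(-1,1)$ and nonincreasing on $[0,1]$, with $f(\pm1)=0$. Put
\[
 \Omega=\{|x|<1,\ 0<y<f(x)\},\qquad \Gamma=\{(x,f(x)):|x|<1\}.
\]
We call $f$ a \emph{Sadovskii profile} if, for some speed $W>0$, the function
\begin{equation}\label{eq:psi}
 \psi(X)=\int_\Omega G(X,Y)\dd Y-Wy
\end{equation}
vanishes on $\Gamma$. The function $\psi$ is defined in all of $\R^2$ and is odd in $y$. The vorticity $\omega=-\Delta\psi$ jumps across three curves: the arc $\Gamma$, its mirror image $\Gamma_-$, and the segment $\Sigma=(-1,1)\times\{0\}$. They meet at the contact points $Z_\pm=(\pm1,0)$.

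This configuration was computed by Sadovskii \cite{Sad}. Its existence was proved by Huang and Tong \cite{HT} with a fixed-point method, and by Choi, Jeong and Sim \cite{CJS} by maximizing the energy; see also \cite{ACJSW}. Qin, Sim and Woo \cite[Theorems 1.3 and 1.5]{QSW} showed that every maximizer is convex and is given, after translation and scaling, by a profile in the above sense. Our results therefore apply to the solutions of both constructions.

The linearized problem was studied by del Pino, Musso and Wei \cite{DMW}. They locate a profile in a band of width $O(10^{-3})$ about an explicit function. For profiles in this band, and for perturbations which keep the vorticity odd in $y$, they prove with computer assistance that the second variation has Morse index one and that its kernel is the horizontal translation. That theorem has since been used to construct colliding vortex rings \cite{DJMW}.

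Mirror symmetry holds $\Sigma$ in place and turns the problem into one on a half-plane. It is not available when the dipole is placed in a general ambient flow or follows a curved path. For the explicit Lamb--Chaplygin dipole, the linearization without symmetry has been analysed in \cite{LSZ,NV}. We know of no corresponding result for the Sadovskii vortex, and our purpose is to determine its kernel in the whole plane. We also remove the band hypothesis and the computer assistance.

Symmetry-breaking perturbations behave quite differently from symmetric ones. Their stream function need not vanish at the contact points, where the potential in the linearized operator has infinite mass. As a result the quadratic form has infinitely many negative directions, and no estimate of coercivity up to finite codimension can hold. The question resembles that of excluding an embedded eigenvalue.

\subsection{Outline of the proof}

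\paragraph{1. The Green kernel on the free arc.}
We prove that $G(X,Y)/(y\eta)$ increases as $X$ moves along $\Gamma$ towards $Y$. This follows from a maximum principle and a few explicit integrals.

\paragraph{2. Mirror-symmetric perturbations.}
After division by the dilation field, the second variation becomes a weighted graph Laplacian with the kernel of Step 1. Its heat flow preserves monotone functions. This gives the half-plane theorem and the convexity of $\Omega$ together. The mechanism is that of the theorem of Atkins, Boman and Hendrickson \cite{ABH} on Fiedler vectors of Robinson matrices; see \cite{NS} for a continuum version. The dilation identity and the odd ground-state identity are taken from \cite{DMW}. Comparison with dilation and estimates of the Green kernel also underlie the convexity proof for maximizers in \cite{QSW}.

\paragraph{3. A monotonicity formula.}
The pressure and the flow angle map a quadrant onto a rectangle. In these coordinates the linearized operator has a single variable coefficient. Its monotonicity turns out to be the Makar-Limanov inequality \cite{ML} in the convex set $\Omega$. We obtain a monotone energy, in the spirit of Kato \cite{Kato}. The elliptic equation for the flow angle is familiar from rigidity theorems for steady flows \cite{HN}.

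\paragraph{4. Counting solutions at contact.}
We enlarge the class of solutions by allowing slow growth at the contact points. In each parity, Step 3 shows that the enlarged class contains at most one solution besides those given by symmetries. An index count, modelled on \cite{LM}, shows that it contains at least one solution of infinite energy. No further solution of finite energy can then exist.

\subsection{The linearized equation and the main theorem}
Let $\rho=|\nabla\psi|$, which is positive on the three open curves, and let $\nu$ be the outer normal of $\Omega$. We begin with the setting of \cite{DMW}. For a normal displacement $h$ of $\Gamma$, put
\[
 \cS h(X)=\int_\Gamma G(X,Y)h(Y)\dd s_Y,\qquad
 \cQ[h]=\int_\Gamma(\rho h^2-h\,\cS h)\dd s,\qquad
 \cH=L^2(\Gamma,\rho\dd s).
\]

\begin{proposition}[Mirror-symmetric perturbations]\label{prop:half}
For every Sadovskii profile, $\Omega$ is convex. The form $\cQ$ is bounded on $\cH$, and
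\[
 \cQ[h]\ge0\qquad\text{whenever }\int_\Gamma yh\dd s=0,
\]
with equality only for multiples of $\nu_1$. It has exactly one negative direction, and its kernel is $\Span\{\nu_1\}$.
\end{proposition}

Now displace each of $\Gamma$, $\Gamma_-$, $\Sigma$ by an arbitrary amount $h$ in the direction $-\nabla\psi/\rho$, keeping the vorticity values $\pm1$. Let $u$ be the variation of $\psi$. The curves remain streamlines to first order when $u-\rho h$ is constant on each of them. If $u\in H^1_{\rm loc}$ and $\int\rho h^2\dd s<\infty$, the three constants agree (Lemma~\ref{lem:energy}), and we subtract their common value from $u$. The jump of $\omega$ in the direction $\nabla\psi$ is $1$ on the arcs and $2$ on the segment. The linearized steady equation is therefore
\begin{equation}\label{eq:lin}
 \cL u:=-\Delta u-u\,\mu=0\quad\text{in }\R^2\setminus\{Z_\pm\},\qquad
 \mu=\frac{\dd s}{\rho}\Big|_{\Gamma\cup\Gamma_-}+\frac{2\dd s}{\rho}\Big|_{\Sigma}.
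\end{equation}
A \emph{Jacobi field} is a weak solution of \eqref{eq:lin} which belongs to $H^1_{\rm loc}(\R^2)$. Nothing is required at the contact points beyond finite kinetic energy. Translations, rotation and dilation give the Jacobi fields
\[
 \psi_x,\qquad\psi_y,\qquad \rot=x\psi_y-y\psi_x,\qquad \dil=x\psi_x+y\psi_y-2\psi .
\]
The last two grow linearly, because they change the travelling velocity.

\begin{theorem}\label{thm:main}
Let $f$ be any Sadovskii profile, and let $u$ be a Jacobi field with $u=O(|X|)$ at infinity. Then
\[
 u\in\Span\{\psi_x,\psi_y,\rot,\dil\}.
\]
In particular, the Jacobi fields with $\nabla u\in L^2(\R^2)$ are exactly the translations $\Span\{\psi_x,\psi_y\}$.
\end{theorem}

Proposition~\ref{prop:half} contains the spectral assertions of \cite[Theorem 1]{DMW}, and corresponds to functions $u$ which are odd in $y$. The energy condition at contact cannot be dropped: the proof produces two more solutions of \eqref{eq:lin}, bounded at infinity, which violate it. The theorem concerns the linearized steady problem, and makes no claim about nonlinear rigidity or dynamical stability.

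\section{The profile and the Green kernel on the free arc}

\subsection{Elementary properties}\label{sec:basic}
Let $\Pi=\{x>0,\ y>0\}$. In the upper half-plane put
\[
 \Phi=\psi/y,\qquad p=-\Phi_x,\qquad q=-\Phi_y .
\]
The signs of $p$ and $q$ are known \cite{HT}; we recall them with the formulas needed later. Let $l=l(t)$ be the half-width of $\Omega$ at height $t$. Integration along horizontal slices gives
\begin{equation}\label{eq:p}
 p(x,y)=\frac1{4\pi y}\int_0^{f(0)}
 \log\Big(1+\frac{16\,x\,y\,l\,t}{((x-l)^2+(y-t)^2)((x+l)^2+(y+t)^2)}\Big)\dd t,
\end{equation}
so $p>0$ in $\Pi$. Since $\omega$ is bounded, $\nabla\psi$ is log-Lipschitz. The function $yq=\psi/y-\psi_y$ is thus continuous, and it vanishes on the horizontal axis and at infinity. Moreover
\begin{equation}\label{eq:Phi}
 -\Delta\Phi=\frac{{\bf1}_\Omega-2q}{y},\qquad
 \Big(-\Delta+\frac2{y^2}\Big)(yq)=\frac{{\bf1}_\Omega}y-\partial_y{\bf1}_\Omega\ge0 .
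\end{equation}
The maximum principle gives $q>0$.

It follows that $\Omega=\{\psi>0,\ y>0\}$ and that $\Gamma$ is a regular level curve, with $f'=-p/q$. By the Schauder estimates for transmission problems and a bootstrap, $\Gamma$ is smooth and $\psi$ is smooth up to each open curve from either side. Formula \eqref{eq:p} gives $p(x,f(x))\ge cx$ for small $x>0$, and hence
\begin{equation}\label{eq:top}
 f''(0)<0 .
\end{equation}
The axis velocity $U(x)=\psi_y(x,0)$ vanishes at $x=1$, by continuity of $\Phi$. Hopf's lemma for $\psi_x$ gives $U'<0$ for $x>0$, $x\ne1$. In particular $\nabla\psi(Z_\pm)=0$, so that
\begin{equation}\label{eq:loglip}
 \rho\le Cr\log(1/r)\qquad\text{for small }r=|X-Z_\pm| .
\end{equation}
At infinity $\psi=-Wy+c_0y|X|^{-2}+O(|X|^{-3})$ with $c_0>0$. Therefore
\begin{equation}\label{eq:far}
 \psi_y=-W+O(|X|^{-2}),\quad \rot=-Wx+O(|X|^{-1}),\quad \dil=Wy+O(|X|^{-1}).
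\end{equation}

\begin{lemma}\label{lem:energy}
Let $u\in H^1_{\rm loc}(\R^2)$. If $u$ solves \eqref{eq:lin}, then $u\in L^2(\mu)$. If there are constants $c_1,c_2,c_3$ such that $u-c_i\in L^2(\mu)$ on the $i$-th curve, then they are equal.
\end{lemma}
\begin{proof}
Test \eqref{eq:lin} with $\chi_n^2u$. Here $\chi_n$ vanishes near $Z_\pm$ and outside a fixed ball, tends to $1$ on the three curves, and satisfies $|\nabla\chi_n|\le C/(r|\log r|)$ near $Z_\pm$. The Hardy inequality with weight $(r\log r)^{-2}$ bounds $\int\chi_n^2u^2\dd\mu$ uniformly.

For the second claim, let $X_i$ be a point of the $i$-th curve on the circle of radius $r$ about $Z_+$. Then
\[
 |c_1-c_2|^2\le3|u(X_1)-c_1|^2+3|u(X_2)-c_2|^2+6\pi r\oint|\nabla u|^2\dd s .
\]
By \eqref{eq:loglip} the right side is integrable against $\dd r/(r|\log r|)$, a measure of infinite mass. Thus $c_1=c_2$, and likewise $c_1=c_3$.
\end{proof}

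The bound \eqref{eq:loglip} also explains the infinite index. For $0\ne\chi\in C_c^\infty(1,2)$, the function $\chi(n^{-1}\log(1/r))$ has Dirichlet integral $O(1/n)$, whereas its norm in $L^2(\mu)$ stays away from zero.

On the quadrant we use the bilinear form
\[
 B(u,\varphi)=\int_\Pi\nabla u\cdot\nabla\varphi\dd X-\int_{(\Gamma\cup\Sigma)\cap\{x>0\}}\frac{u\varphi}{\rho}\dd s .
\]

\begin{lemma}\label{lem:radial}
We have $-ff'\le x$ on $(0,1)$. In particular $f(0)^2\le x^2+f(x)^2$.
\end{lemma}
\begin{proof}
Let $n=y(yp-xq)=\rot-x\Phi$. It is continuous on $\overline\Pi$, and vanishes on $\partial\Pi$ and at infinity. By \eqref{eq:Phi},
\[
 \cL n+2y^{-2}n=-xy^{-1}{\bf1}_\Omega\le0\qquad\text{in }\Pi .
\]
For $\varepsilon>0$ the function $\varphi=(n-\varepsilon)_+$ has compact support in $\Pi$. Since $\psi_x$ is a negative solution there, $B(\varphi,\varphi)=\int\psi_x^2|\nabla(\varphi/\psi_x)|^2\ge0$. Also $\varphi\le y|\psi_x|\le y\rho$. Testing with $\varphi$ gives
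\[
 2\int_\Pi\frac{n\varphi}{y^2}\dd X\le\varepsilon\int_{\Gamma\cap\Pi}\frac\varphi\rho\dd s\le C\varepsilon .
\]
Hence $n\le0$, and $-f'=p/q\le x/f$.
\end{proof}

\subsection{The kernel}
Set
\[
 N(X,Y)=\frac{G(X,Y)}{y\eta}=\frac{\artanh s}{2\pi y\eta},\qquad s=\frac{2y\eta}{(x-\xi)^2+y^2+\eta^2}.
\]
Differentiation shows that, with a positive factor $c(X,Y)$,
\begin{equation}\label{eq:gradN}
 \nabla_XN=-c(X,Y)\,\big(x-\xi,\ y-\eta\,\kappa(s)\big),
\end{equation}
where
\[
 \kappa(s)=\frac1s-\frac{1-s^2}{s^2}\artanh s=\sum_{j\ge1}\frac{2s^{2j-1}}{4j^2-1}.
\]
For $0<s<1$ we have
\begin{equation}\label{eq:kappa}
 \tfrac23s\le\kappa<1,\qquad (1-\kappa)^2\le1-s .
\end{equation}
Indeed, the coefficients of $\kappa$ telescope and have sum $1$, so the coefficient of $s^n$ in $(1-\kappa)/(1-s)$ lies in $(0,\frac1{n+1}]$. This quotient is therefore at most $-s^{-1}\log(1-s)\le(1-s)^{-1/2}$.

\begin{proposition}\label{prop:unimodal}
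Fix $Y=(\xi,\eta)\in\Gamma$. The function $x\mapsto N((x,f(x)),Y)$ is nondecreasing for $x<\xi$ and nonincreasing for $x>\xi$.
\end{proposition}

The proof needs two estimates of $\nabla\Phi$. The quantities $p,q$ and the inequalities of Lemma~\ref{lem:radial} are invariant under dilation of the vortex. In the rest of this section we may therefore scale the point under consideration to have height $1$.

\begin{lemma}\label{lem:q}
We have $q\le5/8$ in $\Pi$. If $X=(x,1)\in\Gamma$ and $x\ge1$, then
\[
 q(X)\ge\frac14-\frac{\log5}{6\pi x}.
\]
\end{lemma}
\begin{proof}
Let $R(a,t)$ be the integral of $-\partial_y\big(y^{-1}G((a',y),(0,t))\big)|_{y=1}$ over $a'>a$. Then
\begin{equation}\label{eq:qrows}
 q(x,1)=\int_0^{f(0)}\{R(x-l,t)-R(x+l,t)\}\dd t .
\end{equation}
The integral of $G$ over a horizontal line is $\min\{y,t\}$, so $R(a,t)+R(-a,t)=t\,{\bf1}_{t<1}$. For $t<1$, \eqref{eq:gradN} shows that $R$ decreases in $a$. With $\zeta=t+ia'$ we have $G/y=\pi^{-1}\Re\int_0^1\zeta(\zeta^2-y^2\sigma^2)^{-1}\dd\sigma$. Differentiating in $y$ and integrating in $a'$ gives
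\begin{equation}\label{eq:R}
 R(a,t)=\frac1\pi\int_0^1\frac{2at\sigma^2\dd\sigma}{a^4+2a^2(t^2+\sigma^2)+(t^2-\sigma^2)^2}>0,\qquad a>0 .
\end{equation}

The heights $t<1$ contribute at most $\int_0^1t\dd t=\frac12$ to \eqref{eq:qrows}. For $t>1$, the function $R$ is odd in $a$, and the denominator in \eqref{eq:R} is at least $2\sqrt2\,at(t^2-\sigma^2)$. These heights contribute at most
\[
 \frac1{\sqrt2\pi}\int_0^1\!\!\int_1^\infty\frac{\sigma^2\dd t\dd\sigma}{t^2-\sigma^2}
 =\frac1{\sqrt2\pi}\int_0^1\sigma\artanh\sigma\dd\sigma=\frac1{2\sqrt2\pi}<\frac18 .
\]

Now let $X\in\Gamma$. For $t<1$ we have $l\ge x$ and $R(x-l,t)\ge t/2$. For $t>1$ we have $l\le x$ and $R(x-l,t)\ge0$. Finally, \eqref{eq:R} and the bound $f(0)^2\le x^2+1\le2x^2$ give
\[
 \int_0^{f(0)}R(x+l,t)\dd t\le\frac1{3\pi x}\int_0^{f(0)}\frac{2t\dd t}{x^2+2t^2}\le\frac{\log5}{6\pi x}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:p}
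Let $X=(x,1)$ and $Y=(\xi,\eta)$ lie on $\Gamma$, with $0<\xi<x$. Put $L=x-\xi$ and $K=\eta-1$. Then
\[
 p(X)\le\frac{\eta\log2}{2\pi}+\frac{L\log3}{4\pi}+\frac{5K}{4L(2-L/x)} .
\]
\end{lemma}
\begin{proof}
Fix $t$. Let $F(x')$ be the logarithm in \eqref{eq:p} at the point $(x',1)$, and put
\[
 D(x')=(x'-l)^2+(t-1)^2,\qquad A=\frac{16xlt}{(x+l)^2+(t+1)^2}.
\]
For $x'=x-\delta\in(\xi,x)$, concavity of the logarithm gives
\[
 F(x')\ge\frac{x'}x\log\Big(1+\frac A{D(x')}\Big)\ge\frac{x'}x\Big(F(x)-\log^+\frac{D(x')}{D(x)}\Big).
\]
If $t\ge\eta$, then $l\le\xi$ and the last term vanishes. If $t<\eta$, maximizing over $l\in\R$ bounds it by $2\arsinh\frac\delta{2|t-1|}$. For $c,T>0$,
\[
 \int_0^T\arsinh\frac ct\dd t=T\arsinh\frac cT+c\arsinh\frac Tc\le T\log2+c\log3,
\]
because the left side minus $T\log2$ is largest at $T=4c/3$. We apply this with $c=\delta/2$, once with $T=1$ and once with $T=K$, and obtain
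\[
 p(x',1)\ge\frac{x'}x\Big(p(X)-\frac{\eta\log2+\delta\log3}{2\pi}\Big).
\]
Integrate over $\xi<x'<x$. The weight $x'/x$ has integral $L(1-\frac L{2x})$, and the weighted mean of $\delta$ is at most $L/2$. Since $\Phi(X)=\Phi(Y)=0$, the left side integrates to
\[
 \Phi(\xi,1)=\int_1^\eta q(\xi,y)\dd y\le\tfrac58K .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unimodal}]
By symmetry and scaling, it is enough to consider $X=(x,1)\in\Gamma$ with $x>0$. Let $S=p(X)/q(X)$ be the absolute slope there, so that $S\le x$ by Lemma~\ref{lem:radial}. By \eqref{eq:gradN}, the derivative in question has the sign of
\[
 \xi-x+S(1-\eta\kappa).
\]
This is positive if $\xi>x$, since then $\eta<1$. It is negative if $\xi\le0$, since $S\le x$.

Suppose that it is positive for some $0<\xi<x$. With $L,K$ as in Lemma~\ref{lem:p}, write $L=\beta S$ and $K=\beta k$. Then $0<\beta<1$ and $\eta\kappa<1-\beta$. By \eqref{eq:kappa},
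\[
 L^2+K^2=\frac{2\eta(1-s)}s\ge\frac43\,\frac{(\eta-\eta\kappa)^2}{\eta\kappa}>\frac43\,\frac{(K+\beta)^2}{1-\beta},
\]
which is the inequality
\begin{equation}\label{eq:lowerS}
 S^2-\beta(S^2+k^2)>\tfrac13(k^2+8k+4).
\end{equation}
In particular $x\ge S>1$, and Lemma~\ref{lem:q} gives $4p(X)=4Sq(X)\ge S-\frac{2\log5}{3\pi}$. We compare this with Lemma~\ref{lem:p}, using $L/x\le\beta$ and
\[
 \frac{2\log5}{3\pi}<\frac7{20},\qquad\frac{2\log2}\pi<\frac9{20},\qquad\frac{\log3}\pi<\frac7{20}.
\]
After multiplication by $S$, the result is
\[
 S^2\le\tfrac45S+\beta\big(\tfrac9{20}kS+\tfrac7{20}S^2\big)+\frac{5k}{2-\beta}.
\]
Since $\frac45S\le\frac16S^2+1$ and $\frac9{20}kS\le\frac1{15}S^2+\frac56k^2$, we get
\[
 \tfrac56S^2\le1+\beta\big(\tfrac5{12}S^2+\tfrac56k^2\big)+\frac{5k}{2-\beta}.
\]
Multiplying by $\frac65(1-\frac\beta2)$ yields $S^2-\beta(S^2+k^2)\le\frac65+3k$. With \eqref{eq:lowerS} this gives $k^2-k+\frac25<0$, which is impossible.
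\end{proof}

\section{Mirror-symmetric perturbations}

\subsection{Division by the dilation field}
Let $z=X\cdot\nu>0$ on $\Gamma$. The divergence theorem and the invariance of $G$ under horizontal translation and dilation give, as in \cite{DMW},
\begin{equation}\label{eq:symm}
 \cS\nu_1=\rho\nu_1,\qquad \cS z=\rho z+Wy\qquad\text{on }\Gamma .
\end{equation}
Parametrize $\Gamma$ by $x$, and introduce the finite measure $\dd m=yz\dd s$. By \eqref{eq:symm},
\[
 \lambda(X):=\int N(X,Y)\dd m(Y)=W+\frac{\rho z}y=W+xp+yq .
\]
Thus $\int\lambda\dd m<\infty$. Moreover $\inf\lambda>W$, because $\liminf p>0$ at $Z_+$ by \eqref{eq:p} and Fatou's lemma. Hence $h=zg$ belongs to $\cH$ exactly when $g\in L^2(\lambda\dd m)$. The inequality
\begin{equation}\label{eq:schur}
 \iint N|g(X)g(Y)|\dd m\dd m\le\int\lambda g^2\dd m
\end{equation}
shows that $\cQ$ is bounded. We have $\int_\Gamma yh\dd s=\int g\dd m$ and
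\begin{equation}\label{eq:QD}
 \cQ[zg]=\cD[g]-W\|g\|^2,\qquad \cD[g]=\frac12\iint N\,(g(X)-g(Y))^2\dd m\dd m ,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(m)$.

The form $\cD$ is closed on its maximal domain in $L^2(m)$, and truncation shows that bounded functions are a form core. Let $\cA$ be the associated self-adjoint operator, and put $\cU_t=e^{-t(\cA-W)}$. By \eqref{eq:symm}, the bounded odd function
\begin{equation}\label{eq:g1}
 g_1=\frac{\nu_1}z=\frac{-f'}{f-xf'},\qquad\text{with}\quad g_1'=\frac{-ff''}{(f-xf')^2},
\end{equation}
satisfies $\cA g_1=Wg_1$.

\begin{lemma}\label{lem:cone}
The operators $\cU_t$ preserve the closed cone of nondecreasing functions in $L^2(m)$.
\end{lemma}
\begin{proof}
The kernel $N_n=\min\{N,n\}$ also has the property in Proposition~\ref{prop:unimodal}. Let $\cA_n$ be the corresponding bounded operator, and take $\varepsilon>0$ with $\varepsilon n\,m(\Gamma)\le\frac12$. Then
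\[
 (I-\varepsilon\cA_n){\bf1}_{\{x>a\}}=
 \begin{cases}
 \varepsilon\int_{\xi>a}N_n(X,Y)\dd m(Y),&x\le a,\\[2pt]
 1-\varepsilon\int_{\xi\le a}N_n(X,Y)\dd m(Y),&x>a .
 \end{cases}
\]
Both expressions are nondecreasing. The first is at most $\frac12$ and the second is at least $\frac12$. These step functions and the constants generate the cone, so $I-\varepsilon\cA_n$ preserves it. The same is then true of $e^{-t\cA_n}=e^{-t/\varepsilon}e^{(t/\varepsilon)(I-\varepsilon\cA_n)}$. The forms of $\cA_n$ increase to $\cD$. By the monotone convergence theorem for closed forms \cite{Simon}, the semigroups converge strongly.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:half}}
\emph{Odd functions.} On the right half $\Gamma_r$ of the arc, the kernel $N_o(X,Y)=N(X,Y)-N(X,(-\xi,\eta))$ and the function $g_1$ are positive, and $(\lambda-W)g_1=\int_{\Gamma_r}N_og_1\dd m$. For bounded odd $g$ this gives
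\[
 \cD[g]-W\|g\|^2=\iint_{\Gamma_r\times\Gamma_r}N_o\,g_1(X)g_1(Y)\Big(\frac g{g_1}(X)-\frac g{g_1}(Y)\Big)^2\dd m\dd m .
\]
By truncation and Fatou's lemma, the left side dominates the right side on the whole odd form domain. Thus $\cA\ge W$ on odd functions, and the odd eigenspace at $W$ is spanned by $g_1$.

\emph{Convexity.} The spectral theorem now gives $\cU_tx\to cg_1$ as $t\to\infty$, where $c>0$ because $\int xg_1\dd m>0$. By Lemma~\ref{lem:cone}, $g_1$ is nondecreasing. Hence $f''\le0$ by \eqref{eq:g1}.

\emph{Even functions.} Let $g$ be even, with mean zero and $|g'|\le1$. The functions $\cU_tx\pm\cU_tg$ are nondecreasing, so the increments of $\cU_tg$ are dominated by those of $\cU_tx$. Both have mean zero, and comparing variances gives $\|\cU_tg\|\le\|\cU_tx\|\le\|x\|$. The spectral measure of $g$ is therefore supported in $[W,\infty)$. Also, $\cU_tg$ converges to the projection $e$ of $g$ onto $\ker(\cA-W)$, and $cg_1\pm e$ are nondecreasing.

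We claim that $e=0$. The function $e$ is even, bounded and locally Lipschitz. It satisfies $(\lambda-W)e=y^{-1}\cS(ze)$, so it is $C^1$, and $e'(0)=0$. Put $e^\sharp(x)=\int_0^x|e'|$, a bounded odd function. Since $e^\sharp\pm e$ are nondecreasing, so are $\cU_te^\sharp\pm e$. It follows that the odd function $\cU_te^\sharp-e^\sharp$ is nondecreasing. It is also orthogonal to $g_1$, and therefore vanishes. Hence $e^\sharp$ is a multiple of $g_1$. But $(e^\sharp)'(0)=0$, while $g_1'(0)>0$ by \eqref{eq:top}. So $e^\sharp=0$, and then $e=0$.

Multiples of the functions $g$ just considered are dense among even functions of mean zero. Thus $\cA\ge W$ on all functions of mean zero, and $\ker(\cA-W)=\Span\{g_1\}$. On constants $\cA$ vanishes. The assertions about $\cQ$ follow from \eqref{eq:QD}.\qed

\section{Pressure and flow angle as coordinates}

\subsection{The change of variables}
For $y\ge0$ define
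\[
 P=\tfrac12\rho^2+\psi_+ .
\]
Up to a constant, $-P$ is the pressure. In $\Omega$ we also put
\[
 M=2\psi\det D^2\psi+\nabla P\cdot\nabla\psi=8\psi^2\det D^2\sqrt\psi .
\]
We use the theorem of Makar-Limanov \cite{ML}; see \cite{Ken} for domains which are not smooth. It states that, in a bounded convex planar domain, the solution of $-\Delta\psi=1$ with zero boundary values has a concave square root.

\begin{lemma}\label{lem:ML}
We have $M>0$ in $\Omega$. The only zeros of $\rho$ in $\overline\Pi$ are $Z_+$ and one point $X_0\in\Omega$ on the vertical axis, at which $D^2\psi$ is invertible.
\end{lemma}
\begin{proof}
Proposition~\ref{prop:half} and the quoted theorem give $M\ge0$. We recall Makar-Limanov's computation. With $\zeta=x+iy$, the function $A=\psi_{\zeta\zeta}$ is holomorphic in $\Omega$, and
\[
 M=\tfrac12\psi-8\psi|A|^2+8\Re(A\psi_{\bar\zeta}^2)+2|\psi_\zeta|^2,\qquad
 M_\zeta=4A'(\psi_{\bar\zeta}^2-2\psi\bar A).
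\]
Hence $M_{\zeta\bar\zeta}=-8\psi|A'|^2\le0$. At the top of $\Gamma$ we have $M=-\psi_{xx}\psi_y^2>0$ by \eqref{eq:top}, so $M>0$ in $\Omega$. Thus $\sqrt\psi$ has negative definite Hessian and exactly one critical point. Elsewhere in the upper half-plane $\psi_y=\Phi-yq<0$, and the horizontal axis was treated in Section~\ref{sec:basic}.
\end{proof}

Define the flow angle by
\[
 \psi_y-i\psi_x=\rho e^{i\theta},\qquad 0<\theta<\pi\quad\text{in }\Pi .
\]
We regard $\infty$ as a boundary point of $\Pi$. The points $Z_+$ and $X_0$ divide $\partial\Pi$ into two arcs. On the arc through the origin $\theta=0$, and on the arc through $\infty$ we have $\theta=\pi$. Direct differentiation gives
\begin{equation}\label{eq:CR}
 P_x=-\rho^2\theta_y,\qquad P_y=\rho^2\theta_x .
\end{equation}
The function $\rho e^{i\theta}$ solves \eqref{eq:lin}. Hence, if $u$ is a real solution and $v=u/\rho$, then near any point of the plane where $\rho\ne0$,
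\begin{equation}\label{eq:v}
 \Div(\rho^2\nabla\theta)=0,\qquad \Div(\rho^2\nabla v)+\rho^2|\nabla\theta|^2v=0 .
\end{equation}
As $\rho$ is locally Lipschitz, $\theta$, $P$ and $v$ belong locally to $W^{2,r}$ for every $r<\infty$.

\begin{lemma}\label{lem:hod}
Let $P_0=\psi(X_0)$. The map $(\theta,P)$ is a homeomorphism from $(\overline\Pi\cup\{\infty\})\setminus\{Z_+,X_0\}$ onto $[0,\pi]\times(0,P_0)$. Its Jacobian is nonzero except at $0$ and $\infty$, and
\begin{equation}\label{eq:gradtheta}
 |\nabla\theta|\asymp|X|\ \text{ near }0,\qquad
 |\nabla\theta|\asymp|X|^{-3}\ \text{ near }\infty,\qquad
 |\nabla\theta|\asymp|X-X_0|^{-1}\ \text{ near }X_0 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:CR}, the map is locally quasiregular in $\Pi$. It is therefore open, with positive local degree. Since $\rho$ is Lipschitz, the local degree is at least two at a zero of $\nabla\theta$, by the Hartman--Wintner theorem \cite{HW}.

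Remove small discs about $Z_+$ and $X_0$. The boundary of the remaining domain is mapped to a closed curve in the strip $0\le\theta\le\pi$. Two of its four pieces lie on the lines $\theta=0$ and $\theta=\pi$. The other two tend uniformly to the lines $P=0$ and $P=P_0$ as the discs shrink. Its winding number about a given point is thus eventually $1$ if the point is inside the rectangle, and $0$ if it is outside the closed rectangle. So $\Pi$ is mapped bijectively onto the open rectangle, without critical points.

On the open edges of $\partial\Pi$, Hopf's lemma gives $\nabla\theta\ne0$. By \eqref{eq:CR}, $P$ is then strictly monotone along each of the two arcs. This proves the claim about the boundary.

Near the origin, $-\psi_x$ is harmonic, positive in $\Pi$ and zero on both axes. Its leading term is thus a positive multiple of $xy$, which gives the first estimate in \eqref{eq:gradtheta}. The other two follow from $c_0\ne0$ and from the invertibility of $D^2\psi(X_0)$.
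\end{proof}

In these coordinates
\begin{equation}\label{eq:metric}
 \dd\theta\dd P=\rho^2|\nabla\theta|^2\dd X,\qquad
 |\nabla v|^2=|\nabla\theta|^2\big(v_\theta^2+\rho^4v_P^2\big),
\end{equation}
and the second equation of \eqref{eq:v} becomes $(\rho^4v_P)_P+v_{\theta\theta}+v=0$. Finally set
\[
 \tau=\tfrac12\log(2P),\qquad w=e^\tau v,\qquad b=1-\frac{\rho^4}{4P^2}=1-\Big(1-\frac{\psi_+}P\Big)^2\in[0,1).
\]
Contact corresponds to $\tau\to-\infty$, and $X_0$ to $\tau\to\tau_*:=\frac12\log(2P_0)$. The linearized equation now reads
\begin{equation}\label{eq:w}
 w_{\tau\tau}+w_{\theta\theta}=F_\tau+F,\qquad F=b\,(w_\tau-w).
\end{equation}

\begin{lemma}\label{lem:b}
We have $b_\tau>0$ on the image of $\Omega\cap\Pi$, and $b=0$ on the image of $\Pi\setminus\Omega$.
\end{lemma}
\begin{proof}
In $\Omega$ we have $\nabla P=(D^2\psi+I)\nabla\psi$. The matrix $D^2\psi+I$ has trace $1$ and determinant $\det D^2\psi$. By the Cayley--Hamilton theorem, $|\nabla P|^2=\nabla P\cdot\nabla\psi-\rho^2\det D^2\psi$. Since $\partial_P=|\nabla P|^{-2}\nabla P\cdot\nabla$, it follows that
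\[
 P^2\,\partial_P\Big(\frac\psi P\Big)=\frac{P\,\nabla P\cdot\nabla\psi-\psi|\nabla P|^2}{|\nabla P|^2}=\frac{\rho^2M}{2|\nabla P|^2}>0 .\qedhere
\]
\end{proof}

\subsection{The monotonicity formula}
By an \emph{even} or \emph{odd solution} we mean a solution $u\in H^1_{\rm loc}(\R^2\setminus\{Z_\pm\})$ of \eqref{eq:lin} which is even in $y$ and has the stated parity in $x$. Since $\rho$ is even in both variables and $v$ is $C^1$, we have $w_\theta=0$ on the image of the horizontal axis. On the image of the vertical axis, $w_\theta=0$ in the even case and $w=0$ in the odd case. Define
\begin{equation}\label{eq:E}
 \cE(\tau)=\int_0^\pi\big\{(1-b)w_\tau^2+bw^2-w_\theta^2\big\}\dd\theta .
\end{equation}

\begin{proposition}\label{prop:mono}
Let $u$ be an even or odd solution. Away from the two values of $\tau$ taken at $0$ and $\infty$, the function $\cE$ is locally absolutely continuous, and
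\begin{equation}\label{eq:mono}
 \cE'(\tau)=\int_0^\pi b_\tau\,(w_\tau-w)^2\dd\theta\ge0 .
\end{equation}
If $u_x(0,0)=0$ and $u={\rm const}+O(|X|^{-2})$ at infinity, then $\cE$ is continuous at those two values. If $u(X_0)=0$, then $\cE(\tau)\to0$ as $\tau\to\tau_*$.
\end{proposition}
\begin{proof}
Equation \eqref{eq:w} can be written as $(1-b)w_{\tau\tau}+bw+w_{\theta\theta}=b_\tau(w_\tau-w)$. Hence
\[
 \partial_\tau\big\{(1-b)w_\tau^2+bw^2-w_\theta^2\big\}+2\,\partial_\theta(w_\theta w_\tau)=b_\tau(w_\tau-w)^2 .
\]
Under either boundary condition $w_\theta w_\tau=0$ on the sides. This gives \eqref{eq:mono}.

The function $u$ is harmonic in $\Omega$ and satisfies the smooth Robin condition $u_y=-u/U$ on $\Sigma$. So $v$ is smooth up to the origin from above, with $v_y(0,0)=0$. The hypotheses of the second claim then give $|\nabla v|=O(|X|)$ at the origin and $|\nabla v|=O(|X|^{-3})$ at infinity. By \eqref{eq:gradtheta} and \eqref{eq:metric}, the integrand of \eqref{eq:E} is bounded near the two exceptional points. Continuity follows by dominated convergence.

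Suppose that $u(X_0)=0$, and put $r=|X-X_0|$. Since $D^2\psi(X_0)$ is invertible, we can write $u=\alpha_1\psi_x+\alpha_2\psi_y+\tilde u$ with $\tilde u=O(r^2)$. Then $v=v_0+\tilde v$, where
\[
 v_0=\alpha_2\cos\theta-\alpha_1\sin\theta,\qquad \tilde v=O(r),\qquad |\nabla\tilde v|=O(1).
\]
By \eqref{eq:gradtheta} and \eqref{eq:metric}, $|\tilde v_\theta|+\rho^2|v_P|=O(r)$. As $1-b=\rho^4e^{-4\tau}\to0$, we conclude that
\[
 \cE(\tau)\longrightarrow2P_0\int_0^\pi\big(v_0^2-(v_0')^2\big)\dd\theta=0 .\qedhere
\]
\end{proof}

\section{The contact tail}

\subsection{The coefficient near contact}
\begin{lemma}\label{lem:contact}
For all sufficiently negative $\tau$,
\begin{equation}\label{eq:bsize}
 b\le\frac C{|\tau|}\quad\text{on }[0,\pi],\qquad b\ge\frac c{|\tau|}\quad\text{for }\frac\pi8\le\theta\le\frac{3\pi}8 .
\end{equation}
On $\Sigma$ near $Z_+$ we have $|U'|\le C|\tau|$.
\end{lemma}
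\begin{proof}
We expand the Biot--Savart integral as in \cite{KS}. Let $r=|X-Z_+|$. Sources in $B_{2r}(Z_+)$ contribute $O(r)$ to $\nabla\psi(X)-\nabla\psi(Z_+)$. For the other sources we expand the kernel to first order. The remainder is $O(r^2|Y-Z_+|^{-3})$, and its integral is again $O(r)$. As $\omega$ is odd in $y$, this gives
\[
 \nabla\psi=\Lambda(r)\,(-y,\,1-x)+O(r),\qquad
 \Lambda(r)=\frac2\pi\int_{\Omega\setminus B_{2r}(Z_+)}\frac{(1-\xi)\eta}{|Y-Z_+|^4}\dd Y .
\]
The convex set $\Omega$ contains a triangle with vertex $Z_+$, so $\Lambda\asymp\log(1/r)$. Also $\Lambda(tr)=\Lambda(r)+O(|\log t|)$. Integration along rays gives $\psi=\Lambda(1-x)y+O(r^2)$. Consequently
\[
 \rho=r(\Lambda+O(1)),\qquad |\tau|\asymp\Lambda,\qquad \frac\psi P=\frac{\sin2\theta}\Lambda+O(\Lambda^{-2}),
\]
which proves \eqref{eq:bsize}. The function $\psi_y+|y|$ is harmonic and $O(r\Lambda)$ in a disc of radius $cr$ about $(1-r,0)$. The interior gradient estimate bounds $U'$.
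\end{proof}

Fix $\tau_0$ very negative. The \emph{tail} is the half-strip $\{\tau<\tau_0,\ 0<\theta<\pi\}$, or the corresponding part of $\Pi$. It stays away from $0$ and $\infty$, and on it $b\le\varepsilon$ for a small absolute constant $\varepsilon$. In the rest of this section $\iint$ denotes integration in $\dd\tau\dd\theta$, and $Dw=(w_\tau,w_\theta)$.

A \emph{tail solution} is a weak solution of \eqref{eq:w} in the tail with Neumann conditions on the sides. That is,
\begin{equation}\label{eq:weak}
 \iint Dw\cdot D\varphi=\iint F\,(\varphi_\tau-\varphi),\qquad F=b(w_\tau-w),
\end{equation}
for all $\varphi\in H^1$ which vanish at $\tau_0$ and for very negative $\tau$. Formula \eqref{eq:mono} holds for tail solutions, with the same proof. We call $w$, and the corresponding $u$, \emph{tempered} if
\[
 \|w\|_*^2:=\iint_{\tau<\tau_0}e^\tau\big(|Dw|^2+w^2\big)<\infty .
\]
Let $\|\cdot\|_n$ be the $L^2$ norm on $(-n-1,-n)\times(0,\pi)$.

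\subsection{Tempered solutions}
\begin{lemma}\label{lem:tempered}
A tempered tail solution satisfies $\cE\ge0$. Moreover $\|Dw\|_n\le C$ and $\|w\|_n\le C\sqrt n$ for all large $n$.
\end{lemma}
\begin{proof}
Write $\cE=\cE_1-\cE_2$, where $\cE_2=\int w_\theta^2\dd\theta$. Since $b\le\varepsilon\le\frac12$, we have $\int F^2\dd\theta\le2\varepsilon\cE_1$. Let $\tilde w$ be $w$ minus its mean in $\theta$, so that $\int\tilde w^2\dd\theta\le\int\tilde w_\theta^2\dd\theta$.

Test the equation on $\{\tau<\tau_0-1\}$ with $\gamma\tilde w$, where $\gamma=e^{-|\tau-\sigma|}$. This is allowed because $w$ is tempered. As $\sigma\to-\infty$ the boundary term is $O(e^\sigma)$, and
\[
 \iint\big(\gamma|D\tilde w|^2+\gamma'\tilde w\tilde w_\tau\big)=\iint F\big(\gamma\tilde w_\tau+(\gamma'-\gamma)\tilde w\big)+O(e^\sigma).
\]
Since $|\gamma'|=\gamma$, the left side is at least $\frac12\iint\gamma|D\tilde w|^2$. The Cauchy--Schwarz inequality gives
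\[
 \int\gamma\,\cE_2\dd\tau\le C\varepsilon\int\gamma\,\cE_1\dd\tau+O(e^\sigma),
\]
with $C$ absolute. For $C\varepsilon\le\frac13$ it follows that
\[
 \int\gamma\,\cE\dd\tau\ge\frac12\int\gamma\,(\cE_1+\cE_2)\dd\tau-O(e^\sigma).
\]
The function $\cE$ is nondecreasing, so the left side tends to $2\cE(-\infty)\in[-\infty,\infty)$. Hence $\cE(-\infty)\ge0$, and the integral on the right stays bounded. This gives $\|Dw\|_n+\|\sqrt b\,w\|_n\le C$. The bound for $\|w\|_n$ follows from \eqref{eq:bsize} and Poincar\'e's inequality.
\end{proof}

Fix a smooth cutoff $\chi=\chi(\tau)$ with values in $[0,1]$, equal to $0$ for $\tau<\tau_0-2$ and to $1$ for $\tau>\tau_0-1$. We also view it as a function on $\Pi$.

\begin{lemma}\label{lem:flux}
Let $j$ be a Jacobi field which is even in $y$. Then $j$ is tempered, and for every tempered tail solution $u$,
\begin{equation}\label{eq:flux}
 \int_\Pi\nabla\chi\cdot(j\nabla u-u\nabla j)\dd X=0 .
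\end{equation}
\end{lemma}
\begin{proof}
Let $J=e^\tau j/\rho=(1-b)^{-1/4}j$. By \eqref{eq:metric}, the Dirichlet integral of $j$ over the tail is comparable to $\iint|Dj|^2$, which is therefore finite. On $\Sigma$ we have $\theta=0$ and $\tau=\log U$, so $\dd\tau/|\tau|\le C\dd x/U$ by Lemma~\ref{lem:contact}. Lemma~\ref{lem:energy} then gives $\int j(\tau,0)^2|\tau|^{-1}\dd\tau<\infty$. These two facts imply $\iint J^2/|\tau|<\infty$.

Test \eqref{eq:weak} for $J$ with $\gamma_n^2J$. Here $\gamma_n(\tau)$ rises linearly from $0$ to $1$ on $(-2n,-n)$, and then equals $1$ up to a fixed cutoff near $\tau_0$. Absorbing the gradient terms, we find
\[
 \iint\gamma_n^2|DJ|^2\le C\iint\big(b+(\gamma_n')^2\big)J^2\le C\iint\frac{J^2}{|\tau|}.
\]
Therefore
\begin{equation}\label{eq:sum}
 \sum_n\Big(\|DJ\|_n^2+\frac1n\|J\|_n^2\Big)<\infty ,
\end{equation}
and in particular $j$ is tempered.

By \eqref{eq:metric}, the integral in \eqref{eq:flux} equals $\int\chi'\,\mathcal W\dd\tau$, where
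\[
 \mathcal W=\int_0^\pi(1-b)(Jw_\tau-wJ_\tau)\dd\theta .
\]
This Wronskian is independent of $\tau$, by \eqref{eq:w}. Averaging over $(-n-1,-n)$ and using Lemma~\ref{lem:tempered}, we get
\[
 \frac{\mathcal W^2}n\le C\Big(\frac1n\|J\|_n^2+\|DJ\|_n^2\Big).
\]
The harmonic series diverges, so \eqref{eq:sum} forces $\mathcal W=0$.
\end{proof}

\begin{lemma}\label{lem:extension}
There is a bounded linear map which assigns to each $w^0\in H^{1/2}(0,\pi)$ a tempered tail solution with trace $w^0$ at $\tau_0$. There is also a nonzero tempered tail solution with zero trace.
\end{lemma}
\begin{proof}
First regard $F$ in \eqref{eq:weak} as given, with $\iint e^\tau F^2<\infty$, and fix $t\in\R$. Let a bar denote the mean in $\theta$. For the mean of $w$ take
\[
 \bar w'=\bar F+t+\int_{\tau_0}^\tau\bar F,\qquad \bar w(\tau_0)=\bar w^0 .
\]
It is estimated by Hardy's inequality $\int e^\tau g^2\le4\int e^\tau(g')^2$, valid on $(-\infty,\tau_0)$ when $g(\tau_0)=0$. For the part of mean zero, subtract an extension of the trace and apply the Lax--Milgram lemma to the form $\iint Dw\cdot D(e^\tau\varphi)$. On functions of mean zero, its diagonal is at least $\frac12\iint e^\tau|Dw|^2$.

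We obtain a solution which is linear in $(F,w^0,t)$ and satisfies
\[
 \|w\|_*\le C\Big(\iint e^\tau F^2\Big)^{1/2}+C_{\tau_0}\big(\|w^0\|_{H^{1/2}}+|t|\big),
\]
with $C$ absolute. Since $b\le\varepsilon$, the equation with $F=b(w_\tau-w)$ is solved by contraction. Take $t=0$ for the first claim, and $w^0=0$, $t=1$ for the second.
\end{proof}

\section{Nondegeneracy in the plane}
Fix one parity in $x$. Let $\cT$ be the space of tempered solutions of this parity which are bounded at infinity. Let $\cF$ be the space of solutions of this parity which are bounded at infinity and are Jacobi fields. All these functions are even in $y$. By Lemma~\ref{lem:flux}, $\cF\subset\cT$. We estimate $\dim\cT$ from above and from below.

Suppose that $u$ is a tempered solution and $j$ is a Jacobi field with the same symmetries, with no condition at infinity on either. Green's identity and \eqref{eq:flux} give
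\begin{equation}\label{eq:fluxinf}
 \int_{\Pi\cap\{|X|=r\}}(j\,\partial_ru-u\,\partial_rj)\dd s=0\qquad\text{for all large }r .
\end{equation}

\subsection{The upper bound}
\begin{proposition}\label{prop:upper}
We have $\dim\cT\le2$ in the even case, and $\dim\cT\le1$ in the odd case.
\end{proposition}
\begin{proof}
Let $u\in\cT$, and consider the three conditions
\begin{equation}\label{eq:three}
 u_x(0,0)=0,\qquad u(X_0)=0,\qquad u={\rm const}+O(|X|^{-2})\ \text{ at infinity}.
\end{equation}
In the even case the first and the third hold by symmetry. In the odd case the second holds by symmetry, and $u=ax|X|^{-2}+O(|X|^{-3})$. By \eqref{eq:far}, the integral \eqref{eq:fluxinf} with $j=\rot$ tends to $\pi Wa/2$. So $a=0$, and the third condition holds as well. In both cases \eqref{eq:three} defines a subspace of $\cT$ of codimension at most one.

Let $u$ belong to this subspace. By Proposition~\ref{prop:mono}, $\cE$ is nondecreasing on $(-\infty,\tau_*)$ and tends to $0$ at $\tau_*$. By Lemma~\ref{lem:tempered}, it is nonnegative in the tail. Hence $\cE\equiv0$. Formula \eqref{eq:mono} and Lemma~\ref{lem:b} give $w_\tau=w$, that is $v_P=0$, in $\Omega\cap\Pi$. There the equation reduces to $v_{\theta\theta}+v=0$. Thus $u=\alpha_1\psi_x+\alpha_2\psi_y$ in an open subset of $\Omega$.

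The difference of the two sides is harmonic in $\Omega$, so it vanishes in $\Omega$ and on $\Gamma$. By \eqref{eq:lin} it is then harmonic across $\Gamma$, and it vanishes in the upper half-plane. For $x>1$ we have $u_y(x,0)=\psi_{yy}(x,0)=0$ and $\psi_{xy}(x,0)<0$, so $\alpha_1=0$. In the odd case parity also gives $\alpha_2=0$. The subspace therefore has dimension at most one in the even case, and is trivial in the odd case.
\end{proof}

\subsection{The lower bound}
\begin{proposition}\label{prop:lower}
In either parity, $\dim\cT\ge\dim\cF+1$.
\end{proposition}
\begin{proof}
Call $\{\tau>\tau_0\}\subset\Pi$ the \emph{core}. The conformal map $\zeta\mapsto(\zeta+1)^{-1}$ takes it to a bounded Lipschitz domain. Let $\cY$ be the space $H^1$ of that domain, pulled back to the core. In the odd case we impose zero trace on the vertical axis.

By Lemma~\ref{lem:extension}, each $u\in\cY$ has an extension $Eu$ to $\Pi$ which is a tempered solution in the tail, and which depends linearly and boundedly on $u$. Let $u_*$ be the tail solution with zero trace from that lemma, extended by zero to the core. Define
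\[
 \mathcal M:\cY\oplus\R\to\cY^*,\qquad
 \langle\mathcal M(u,t),\varphi\rangle=B(Eu+tu_*,\ \chi E\varphi).
\]
Since $Eu+tu_*$ solves the equation in the tail, $\chi E\varphi$ may be replaced here by any finite-energy extension of $\varphi$ which vanishes near $Z_+$. If $\mathcal M(u,t)=0$, then $Eu+tu_*$ is thus a weak solution in all of $\Pi$, with the boundary conditions of its parity. It has finite Dirichlet integral near infinity, and so it is bounded there. Hence $\ker\mathcal M$ injects into $\cT$.

The form $\langle\mathcal M(u,0),\varphi\rangle$ equals $\int\chi\,\nabla Eu\cdot\nabla E\varphi$ plus two terms. One is $\int E\varphi\,\nabla\chi\cdot\nabla Eu$. The other is an integral of traces over a compact part of $\Gamma\cup\Sigma$. Both are compact forms on $\cY$, while the leading term is coercive after the $L^2$ product is added. So $\mathcal M(\cdot,0)$ is Fredholm of index zero, and $\mathcal M$ has index one.

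Let $j\in\cF$, and let $\hat u=Eu+tu_*$ with $(u,t)$ arbitrary. Since $j$ is a solution which is bounded at infinity, $B(j,\chi\hat u)=0$. By Lemma~\ref{lem:flux},
\[
 \langle\mathcal M(u,t),j\rangle=B(\hat u,\chi j)-B(j,\chi\hat u)
 =\int_\Pi\nabla\chi\cdot(j\nabla\hat u-\hat u\nabla j)\dd X=0 .
\]
Restriction to the core is injective on $\cF$, by the unique continuation argument in the proof of Proposition~\ref{prop:upper}. The cokernel of $\mathcal M$ therefore has dimension at least $\dim\cF$, and its kernel has dimension at least $\dim\cF+1$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:upper} and \ref{prop:lower} give
\begin{equation}\label{eq:F}
 \cF=\Span\{\psi_y\}\ \text{ in the even case},\qquad \cF=\{0\}\ \text{ in the odd case}.
\end{equation}
Let $u$ be a Jacobi field with $u=O(|X|)$. The measure $\mu$ is invariant under both reflections, so we may assume that $u$ has a parity in each variable. Near infinity $u$ is harmonic, and we use its expansion there.

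Suppose that $u$ is odd in $y$. After subtracting a multiple of $\dil$, we have $u=O(|X|^{-1})$. By Lemma~\ref{lem:energy}, $h=u/\rho$ belongs to $\cH$. In the upper half-plane, $u$ and $\cS h$ have the same Laplacian, zero boundary trace and finite Dirichlet integral; for $\cS h$ this follows from \eqref{eq:schur}. Hence $u=\cS h$, and $h$ lies in the kernel of $\cQ$. By Proposition~\ref{prop:half}, $u$ is a multiple of $\cS\nu_1=-\psi_x$.

Suppose that $u$ is even in $y$ and odd in $x$. After subtracting a multiple of $\rot$, it is bounded at infinity. It then vanishes by \eqref{eq:F}.

Suppose that $u$ is even in both variables. Then $u=a\log|X|+{\rm const}+O(|X|^{-2})$. Identity \eqref{eq:fluxinf} with $j=\psi_y$ gives $a=0$. By \eqref{eq:F}, $u$ is a multiple of $\psi_y$.

Finally, a Jacobi field with $\nabla u\in L^2(\R^2)$ is bounded at infinity. By \eqref{eq:far}, it has no component along $\rot$ or $\dil$.
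\end{proof}

By \eqref{eq:F}, equality holds in Propositions~\ref{prop:upper} and \ref{prop:lower}. Thus $\cT/\cF$ is one-dimensional in each parity. This gives the two solutions of \eqref{eq:lin} mentioned after Theorem~\ref{thm:main}: they are bounded at infinity and have infinite energy at the contact points.

\end{document}
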